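\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}

\title[The FA1f model at every density]{Exponential convergence for the Fredrickson-Andersen one spin facilitated model at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Fredrickson-Andersen one spin facilitated model on $\mathbb{Z}^d$ converges exponentially fast to equilibrium at every density and from every configuration containing a particle. The result holds on graphs whose balls have volume $\exp(o(\sqrt r))$, and on all graphs of uniformly subexponential growth if the density exceeds $1/2$. It fails on nonamenable graphs at small density. The main tool is a localized entropy inequality, applied to the process conditioned on a rare event.
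\end{abstract}

\maketitle

\section{Introduction} \label{intro}

Throughout the paper $G=(V,E)$ is a connected graph of bounded degree with at least two vertices. We write $d$ for its distance, $x\sim y$ for neighbors and $B(x,r)=\{y: d(x,y)\le r\}$. Fix $q\in(0,1)$ and put $p=1-q$. In a configuration $\eta\in\{0,1\}^V$, a site $x$ is occupied by a particle if $\eta(x)=1$ and is empty otherwise. The Fredrickson-Andersen one spin facilitated model (FA1f) is the spin system $(\eta_t)_{t\ge0}$ with generator
$$
\cL g=\sum_{x\in V} c_x\, b_x\, \nabla_x g ,\qquad \nabla_x g=g^x-g,\qquad g^x(\eta)=g(\eta^x).
$$
Here $\eta^x$ is $\eta$ flipped at $x$, $c_x$ is the indicator that $x$ has an occupied neighbor, and $b_x$ equals $q$ if $x$ is empty and $p$ if $x$ is occupied. We denote the semigroup by $P_t$ and the law of the process started from $\eta$ by $\PP^\eta$.

The Bernoulli product measure $\nu_q$ is reversible, but the process is not attractive. The empty configuration $\bar 0$ is frozen and cannot be reached from $\Omega=\{0,1\}^V\setminus\{\bar 0\}$. We write $\delta_y$ for the configuration whose only particle is at $y$, and
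$$
D_x(\eta)=\min\{d(x,y):\eta(y)=1\}
$$
for the distance from $x$ to the nearest particle.

Convergence to $\nu_q$ from general initial conditions has been known only for $q$ above a threshold. Blondel, Cancrini, Martinelli, Roberto and Toninelli \cite{bcmrt} treated $q>1/2$ on graphs of polynomial growth, for initial laws with particles spread throughout the graph. Their rate is exponential on $\mathbb{Z}$ and stretched exponential on $\mathbb{Z}^d$, $d\ge2$. Mountford and Valle \cite{mv} obtained an exponential rate from $\delta_y$ for $q$ close to one, when balls have volume at most $\vartheta\exp(\tilde\vartheta r^{1-\varepsilon})$ for some $\varepsilon\in(0,1)$. For large $q$ there are also results on the front and on cutoff in dimension one \cite{bdt,ertul}, and on general kinetically constrained models \cite{mareche,ht}. Results for small $q$ concern oriented constraints or initial laws close to equilibrium \cite{cmst,chleboun}. Martinelli, Shapira and Toninelli \cite[Conjectures 1 and 2]{mst} conjecture that, on $\mathbb{Z}$ and for all $q$, convergence holds from every law on $\Omega$ and is exponential when $D_0$ has an exponential tail. The first conjecture is listed as open in the recent work \cite{gm}, which studies the model with added noise.

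We prove both conjectures, in every dimension. Let $F:\mathbb{Z}_+\to\mathbb{Z}_+$ be nondecreasing, with $F(r)\ge r+1$, and suppose that $|B(x,r)|\le F(r)$ for all $x$ and $r$. This bound passes to connected subgraphs, and $\kappa=F(1)$ bounds the degrees. We work under either of the following conditions:
\begin{itemize}
\item[(A)] $q\in(0,1)$ is arbitrary and $\log F(r)=o(\sqrt r)$;
\item[(B)] $q>1/2$ and $\log F(r)=o(r)$.
\end{itemize}
Unless stated otherwise, all constants are positive and depend only on $q$ and $F$. The values of $c$ and $C$ may change from line to line.

\begin{theorem} \label{theorem:main}
Let $G$ be infinite and assume (A) or (B). There are constants $v,c,C$ such that
$$
\big|\PP^\eta(\eta_t\in\Gamma)-\nu_q(\Gamma)\big|\le Ce^{-ct}
$$
for every $t\ge0$, every $\eta\in\Omega$, every $y$ with $\eta(y)=1$ and every event $\Gamma$ that depends only on the sites of $B(y,vt)$.
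\end{theorem}

Taking for $y$ a particle nearest to a given site $z$, we get the following.

\begin{corollary} \label{cor:main}
Under the same hypotheses, for every law $\mu$ on $\Omega$ and every event $\Gamma$ that depends only on $B(z,r)$,
$$
\big|\PP^\mu(\eta_t\in\Gamma)-\nu_q(\Gamma)\big|\le Ce^{-ct}+\mu(D_z>vt-r).
$$
In particular, the invariant probability measures on $\{0,1\}^V$ are exactly the mixtures of $\nu_q$ and the point mass at $\bar0$.
\end{corollary}

On $\mathbb{Z}^d$, the last assertion was known for $d=1$ and for translation invariant measures \cite{mst}. The same survey conjectures that the mixing time on boxes is linear in their side for all $q$. We prove this for the chain on $\Omega$, which for finite $G$ is irreducible with equilibrium $\nu_q(\,\cdot\,|\,\Omega)$.

\begin{theorem} \label{theorem:finite}
Let $G$ be finite and assume (A) or (B). The total variation mixing time of the FA1f process on $\Omega$ lies between $c\diam(G)$ and $C\diam(G)$.
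\end{theorem}

Some restriction on the graph is needed for a result that covers all $q$. Recall that an infinite graph is nonamenable if the ratio between the boundary and the volume of its finite sets is bounded away from zero. Regular trees of degree at least three are examples.

\begin{theorem} \label{theorem:tree}
Let $G$ be a nonamenable graph of bounded degree. There are $q_0,c>0$, depending on $G$, such that for $q<q_0$, $x,y\in V$ and $t\ge0$,
$$
\PP^{\delta_y}\big(\eta_t(x)=1\big)\le C(G,x,y)\,e^{-cqt}.
$$
\end{theorem}

\begin{remark}
Every graph considered in \cite{mv} satisfies the growth bound in (B), so Theorem \ref{theorem:main} contains the theorem of \cite{mv} and extends it to all $q>1/2$. If $\varepsilon>1/2$, the extension is to all $q$. We do not settle the case $q\le1/2$ on graphs of subexponential growth that violate (A).
\end{remark}

We now describe the main steps. Theorems \ref{theorem:main} and \ref{theorem:finite} follow from two estimates that are uniform over finite graphs. The first says that empty regions are invaded at linear speed and are unlikely to form again.

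\begin{proposition} \label{prop:holes}
Let $G$ be finite and assume (A) or (B). There are constants $\theta,c_0,C_0$ such that, for all $x\in V$, $\eta\in\Omega$ and $t\ge0$,
$$
\EE^\eta\big[e^{\theta D_x(\eta_t)}\big]\le C_0\big(1+e^{\theta D_x(\eta)-c_0t}\big).
$$
\end{proposition}

For $q>1/2$ this is the estimate of \cite[Section 4]{bcmrt}, and its extension to small $q$ is the missing ingredient pointed out there. The second estimate converts it into exponential decay of the relative entropy. It is new also for $q>1/2$.

\begin{proposition} \label{prop:entropy}
Let $G$ be finite and assume (A) or (B). There is a constant $\tau\ge1$ with the following property. If $\max_xD_x(\eta)\le r$ and $f_t$ is the density with respect to $\nu_q$ of the law of $\eta_{\tau r+t}$ under $\PP^\eta$, then
$$
\nu_q[f_t\log f_t]\le C|V|\,e^{-c\min\{t,|V|\}},\qquad t\ge0 .
$$
\end{proposition}

Before deducing the theorems we record two standard facts. In the Harris scheme every site carries a rate one Poisson clock, and every ring carries an independent Bernoulli mark of parameter $q$. At a ring, the site takes the value of the mark if it has an occupied neighbor. Call a self-avoiding path $x_0,\dots,x_m$ a \emph{chain} in a time interval if the clocks of $x_1,\dots,x_m$ ring in this order during the interval. Disagreements between two processes driven by the same scheme spread only along chains. For an interval of length $s$ and an integer $m\ge e^2\kappa s$, a union bound gives
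\begin{equation} \label{eq:speed}
\PP\big(\text{a chain with $m$ steps starts in }A\big)\le |A|\frac{(\kappa s)^m}{m!}\le |A|e^{-m}.
\end{equation}

Next, $D_x$ can increase only when there is a unique nearest particle and it disappears. This happens at rate at most $p$ and requires an occupied neighbor, so the increase equals one. Hence, in the stochastic order,
\begin{equation} \label{eq:poisson}
D_x(\eta_t)\le D_x(\eta_0)+\mathrm{Poisson}(t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Proposition \ref{prop:holes} also holds on $G$. To see this, apply it on the subgraph induced by $B(x,r)$, let $r\to\infty$ in the expectation of $\exp(\theta\min\{D_x,k\})$ using \eqref{eq:speed}, and then let $k\to\infty$.

We may assume that $t$ is large. Put
$$
v=\min\Big\{\frac12,\frac{c_0}{4\theta}\Big\},\qquad m=\lfloor vt\rfloor,\qquad s=\frac{m}{e^2\kappa},\qquad k=\Big\lfloor\frac{s}{4\tau}\Big\rfloor .
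$$
For $x\in B(y,2m)$ we have $\theta D_x(\eta)\le c_0t/2\le c_0(t-s)$. Thus, outside an event of probability $2C_0F(2m)e^{-\theta k}$, we have $D_x(\eta_{t-s})\le k$ for all such $x$. Condition on a configuration $\eta_{t-s}$ with this property.

Let $G'$ be the subgraph induced by $B(y,2m)$. From any vertex of $G'$, at most $k$ steps towards $y$ lead to a vertex $x'$ with $B(x',k)\subset B(y,2m)$. So every vertex of $G'$ is within distance $2k$, measured in $G'$, of a particle. Starting at time $t-s$, run the process on $G'$ with the same Harris scheme. By Proposition \ref{prop:entropy}, its relative entropy at time $t$ is at most $CF(2m)e^{-cs}$. By \eqref{eq:speed}, it agrees with $\eta_t$ on $B(y,m)$ outside an event of probability $F(2m)e^{-m}$. Since $F(2m)=e^{o(t)}$, Pinsker's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:finite}]
Let $r=\diam(G)$, so that $r<|V|\le F(r)$. Only finitely many graphs have a given diameter, so we may take $r$ large. At time $(\tau+1)r$ the relative entropy with respect to $\nu_q$ is at most $CF(r)e^{-cr}$, and $\nu_q(\bar0)\le p^r$. This gives the upper bound.

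For the lower bound, let $y$ be an endpoint of a geodesic of length $r$ and put $m=\lfloor r/2\rfloor$. Start from $\delta_y$. By \eqref{eq:speed}, at time $m/(e^2\kappa)$ all sites at distance at least $m$ from $y$ are empty with probability at least $1-e^{-m}$. In equilibrium this event has probability at most $p^m/q$.
\end{proof}

Section \ref{sec:holes} proves Proposition \ref{prop:holes}, Section \ref{sec:entropy} proves Proposition \ref{prop:entropy}, and Section \ref{sec:tree} proves Theorem \ref{theorem:tree}. From now on we write $\nu=\nu_q$.

\section{Proof of Proposition \ref{prop:holes}} \label{sec:holes}

Under (B) we recall the computation of \cite{bcmrt}. When $D_x\ge1$, it decreases by one at rate at least $q$. It increases by one at rate at most $p$. Therefore
$$
\cL e^{\theta D_x}\le\big[p(e^\theta-1)-q(1-e^{-\theta})\big]e^{\theta D_x}+1 .
$$
The bracket is negative for small $\theta$, and the proposition follows. In the rest of this section we assume (A).

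The argument has three stages. In the first we introduce a free energy, which vanishes when a region is empty and is maximal in equilibrium. We show that it is produced at a positive rate as long as it is small and the region contains a particle. Part of it may be lost through the boundary. In the second stage we average over concentric balls with slowly decreasing weights, and show that the loss is then at most half of the production, up to a negligible error. In the third stage we apply this to the process conditioned on emptying all the balls. Its free energy must return to zero, and this forces the conditioning event to be very unlikely.

Splitting the derivative of a local entropy into bulk and boundary terms is the method of Holley and Stroock \cite{hs}, which was used for the stationary measures of FA1f in \cite{mst}. Weighted sums of local entropies appear in Fritz \cite{fritz}, and our treatment of the conditioning is in the spirit of Donsker and Varadhan \cite{dv}. The new points are the boundary estimate for degenerate rates and its use to exclude the frozen state.

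\subsection{First Stage.} \label{firststage}

For $A\subset V$, let $\eta_A$ be the restriction of $\eta$ to $A$. Let $\nu_A$ be the operator that averages over the spins in $A$, and let $\Var_A$ and $\Ent_A$ be the corresponding variance and entropy. If $f$ is a probability density with respect to $\nu$, then $f_A=\nu_{V\setminus A}f$ is the density of its marginal on $A$. We write $\nu[g;S]$ for the integral of $g$ over an event $S$. Let $c_x^A$ be the indicator that $x$ has an occupied neighbor in $A$, and put
$$
\cE_A(g)=\sum_{x\in A}\nu\big[c^A_x\Var_xg\big].
$$
If $\chi\ge0$ does not depend on $\eta(x)$, then the measure $\chi b_x\nu$ is invariant under $\eta\mapsto\eta^x$, and
\begin{equation} \label{eq:sym}
\nu\big[\chi b_x(\nabla_xg)^2\big]=2\nu[\chi\Var_xg]=2pq\,\nu\big[\chi(\nabla_xg)^2\big].
\end{equation}

We use one earlier result on the model. By \cite[Theorem 6.4]{cmrt}, restated in \cite[Section 3]{bcmrt}, the spectral gap of the FA1f process on the nonzero configurations of a finite connected graph is bounded below by a positive constant depending only on $q$. Thus, for connected $A$ and $\langle g\rangle_A=\nu_A(g\,|\,\eta_A\ne0)$,
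\begin{equation} \label{eq:gap}
\nu\big[(g-\langle g\rangle_A)^2;\eta_A\ne0\big]\le C\,\cE_A(g).
\end{equation}
Let $S\subset\{\eta_A\ne0\}$ depend only on $\eta_A$. From $g^2\le2(g-\langle g\rangle_A)^2+2\langle g^2\rangle_A$ and $\nu(\eta_A\neq0)\ge q$ we obtain
\begin{equation} \label{eq:rare}
\nu[g^2;S]\le C\,\cE_A(g)+\frac2q\,\nu(S)\,\nu[g^2;\eta_A\ne0].
\end{equation}

\begin{lemma} \label{lem:single}
If $A$ is connected and $x\in A$, then for every $g$,
$$
\nu[g^2;\eta_A=\delta_x]\le C\sum_{z\in A}e^{-c\,d(x,z)}\,\nu\big[c^A_z\Var_zg\big]+Ce^{-c|A|}\nu[g^2].
$$
\end{lemma}

\begin{proof}
Choose connected sets $\{x\}=A_1\subset A_2\subset\dots\subset A_{|A|}=A$ with $|A_k|=k$, and put
$$
u_k=\nu\big[g^2;\ \eta_{A_k}\ne0,\ \eta_{A\setminus A_k}=0\big].
$$
Fix $j$ such that $2p^j/q\le1/2$. For $k+j\le|A|$, apply \eqref{eq:rare} on $A_{k+j}$ to the function $g\one\{\eta_{A\setminus A_{k+j}}=0\}$. This gives
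$$
u_k\le C\,\cE_{A_{k+j}}(g)+\tfrac12u_{k+j}.
$$
Iterate from $k=1$ for as long as possible, and bound the last $u_k$ by $\nu[g^2]$. Since $z\in A_k$ implies $k>d(x,z)$, the stated bound on $u_1$ follows.
\end{proof}

\begin{lemma} \label{lem:blocks}
If $A$ is connected and $j$ is an integer with $1\le j\le|A|$, then $A$ has a partition into connected blocks whose sizes lie between $j$ and $(\kappa+1)j$.
\end{lemma}

\begin{proof}
Take a rooted spanning tree of $A$. Among the subtrees formed by a vertex and all its descendants, choose a minimal one with at least $j$ vertices. It has at most $1+\kappa(j-1)$ vertices. Remove it and repeat while at least $j$ vertices remain. The vertices left at the end, if any, form a connected set, which we attach to an adjacent block.
\end{proof}

The \emph{free energy} in $A$ of a probability density $f$ is
$$
\Phi_A(f)=|A|\log(1/p)-\nu[f_A\log f_A].
$$
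It satisfies $|\Phi_A(f)|\le C|A|$, and it is zero if $f$ is supported on $\{\eta_A=0\}$.

\begin{lemma} \label{lem:production}
There are constants $j_0,c_1,C_1$ such that, for every connected $A$, every integer $j$ with $j_0\le j\le|A|$ and every probability density $f$,
$$
\cE_A\big(\sqrt{f_A}\big)\ge c_1\,\nu[f;\eta_A\ne0]-\frac{\Phi_A(f)}{C_1j}.
$$
\end{lemma}

\begin{proof}
Let $u=f_A$, and let $Q$ be a block of the partition in Lemma \ref{lem:blocks}. Fix the spins outside $Q$ and write
$$
\pi=p^{|Q|},\quad \nu^*=\nu_Q(\,\cdot\,|\,\eta_Q\ne0),\quad \mu_0=\nu_Q[u;\eta_Q=0],\quad \mu_1=\nu_Q[u;\eta_Q\ne0].
$$
The chain rule for entropy, together with $\mu_0,\mu_1\le\nu_Qu$, gives
$$
\Ent_Qu\le\mu_0\log\frac1\pi+\mu_1\log\frac1{1-\pi}+(1-\pi)\Ent_{\nu^*}u .
$$
For any probability measure on a finite set with smallest atom $\alpha>0$, one has $\Ent(g^2)\le(2+\log(1/\alpha))\Var(g)$; see \cite[Appendix]{dsc}. Hence $\Ent_{\nu^*}u\le C|Q|\Var_{\nu^*}\sqrt u$. Also $\log((1-\pi)/\pi)\ge c|Q|$ if $j_0$ is large. Integrating over the remaining spins and using \eqref{eq:gap}, we obtain
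$$
|Q|\log(1/p)-\nu[\Ent_Qu]\ge cj\,\nu[f;\eta_Q\ne0]-Cj\,\cE_Q(\sqrt u).
$$
Now sum over the blocks. The lemma follows from the tensorization inequality $\nu[u\log u]\le\sum_Q\nu[\Ent_Qu]$ and from $\sum_Q\cE_Q\le\cE_A$.
\end{proof}

\subsection{Second Stage.} \label{secondstage}

Let $R$ be a large integer. How large it must be will depend only on $q$ and $F$. Fix $o\in V$ and suppose that some vertex is at distance more than $R$ from $o$. Write
$$
\Lambda_n=B(o,n),\qquad S_n=\{x:d(o,x)=n\},\qquad f_n=f_{\Lambda_n}.
$$
Then $\Lambda_n$ is connected, and $|\Lambda_n|>R$ for $n\ge R$. With constants $\alpha_1,\alpha_2$ to be chosen below, put
$$
N=F(5R),\qquad \ell=\lceil\alpha_1\log N\rceil,\qquad \beta=\frac1{1+\alpha_2\ell}.
$$
Condition (A) says that
\begin{equation} \label{eq:scale}
\ell\log N=o(R).
\end{equation}
This is the only place where we need more than subexponential growth. For large $R$ we have $2\le\ell\le R\le N$.

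Given $m\in\{3R,4R\}$, define probability weights on $\{m,\dots,m+R\}$ by
$$
w_n=\beta(1-\beta)^{n-m}\quad(m\le n<m+R),\qquad w_{m+R}=(1-\beta)^R .
$$
They satisfy
\begin{equation} \label{eq:weights}
w_n=\frac1{\alpha_2\ell}\sum_{j>n}w_j\qquad\text{for } m\le n<m+R .
\end{equation}
For a probability density $f$, set
$$
\Phi(f)=\sum_nw_n\Phi_{\Lambda_n}(f),\qquad J(f)=\sum_nw_n\,\cE_{\Lambda_n}\big(\sqrt{f_n}\big).
$$
Call $f$ \emph{admissible} if it is positive on $\Omega$ and vanishes at $\bar0$. In that case $\psi_f=\sum_nw_n\log f_n$ is well defined on $\Omega$. Since $c_x(\eta)=1$ implies $\eta,\eta^x\in\Omega$, all the ratios and logarithms below make sense.

\begin{lemma} \label{lem:key}
The constants $\alpha_1,\alpha_2$ can be chosen so that, for all large $R$ and every admissible $f$,
$$
\ell\sum_{x\in V}\nu\Big[f\,c_xb_x\big(e^{\nabla_x\psi_f/\ell}-1\big)\Big]\le-J(f)+N^{-2}.
$$
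\end{lemma}

\begin{proof}
In this proof $c$ and $C$ do not depend on $\alpha_1,\alpha_2$. Let $\varphi(s)=\ell(s^{1/\ell}-1)$. Since $\ell\ge2$, we have $\varphi(s)\le2(\sqrt s-1)$ for all $s>0$. By Jensen's inequality, the left side in the statement is at most
$$
\sum_nw_n\sum_{x\in\Lambda_n}\nu\big[f\,c_xb_x\,\varphi(f_n^x/f_n)\big].
$$
For each $n$ write $c_x=c_x^{\Lambda_n}+\tilde c_x$. The indicator $\tilde c_x$ does not depend on $\eta(x)$, and for $x\in\Lambda_n$ it vanishes unless $x\in S_n$. Define
$$
I_n(z)=\nu\big[c_z^{\Lambda_n}\Var_z\sqrt{f_n}\big]\quad(z\in\Lambda_n),\qquad I_n(z)=0\quad(z\notin\Lambda_n).
$$
The function $(a,b)\mapsto(\sqrt a-\sqrt b)^2$ is convex and $c_z^{\Lambda_n}\le c_z^{\Lambda_{n+1}}$, so $I_n(z)$ is nondecreasing in $n$.

\smallskip
\noindent\emph{Step 1: the bulk terms.} In the term with $c_x^{\Lambda_n}$ we may replace $f$ by $f_n$. By \eqref{eq:sym}, this term is at most
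$$
2\nu\Big[c_x^{\Lambda_n}b_x\big(\sqrt{f_nf_n^x}-f_n\big)\Big]=-2I_n(x).
$$
So the bulk terms contribute at most $-2J(f)$ in total.

\smallskip
\noindent\emph{Step 2: symmetrizing a boundary term.} Fix $n<m+R$ and $x\in S_n$. Write $u=f_n$, $\tilde u=f_{n+1}$ and $s=u^x/u$. Pairing $\eta$ with $\eta^x$, the boundary term becomes
$$
T_x=\nu\big[\tilde c_xb_x\,\tilde u\,\varphi(s)\big]=\nu\Big[\tilde c_xb_x\big(\tilde u\,\varphi(s)+\tilde u^x\varphi(1/s)\big);\,s>1\Big].
$$
For $s>1$ we have $\varphi(1/s)=-s^{-1/\ell}\varphi(s)$ and $1-s^{-1/\ell}\le\varphi(s)/\ell$. Hence
\begin{align*}
\tilde u\,\varphi(s)+\tilde u^x\varphi(1/s)
&=\varphi(s)\Big(\tilde u\,(1-s^{-1/\ell})+(\tilde u-\tilde u^x)s^{-1/\ell}\Big)\\
&\le\frac1\ell\,\tilde u\,\varphi(s)^2+2\sqrt{\tilde u}\,\varphi(s)\,\big|\nabla_x\sqrt{\tilde u}\big|\\
&\le\frac2\ell\,\tilde u\,\varphi(s)^2+\ell\big(\nabla_x\sqrt{\tilde u}\big)^2 .
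\end{align*}
Since $\tilde c_x\le c_x^{\Lambda_{n+1}}$, it follows that
\begin{equation} \label{eq:Tx}
T_x\le2\ell\,I_{n+1}(x)+\frac2\ell\,\nu\big[\tilde c_x\,\tilde u\,\varphi(s)^2;\,s>1\big].
\end{equation}

Partition $\Lambda_n$ into connected blocks with sizes between $\ell$ and $(\kappa+1)\ell$. Let $Q$ be the block of $x$, and let $O_x$ be the event that $Q\setminus\{x\}$ contains a particle. We split the last term of \eqref{eq:Tx} into the part $T_x'$ on $O_x$ and the part $T_x''$ on its complement.

\smallskip
\noindent\emph{Step 3: the block contains another particle.} Bound $\tilde c_x$ by one, after which $\tilde u$ may be replaced by $u$. For $s>1$ we have $u\varphi(s)^2\le4(\nabla_x\sqrt u)^2$. On $O_x$, both $\eta$ and $\eta^x$ are nonzero on $Q$, and $\langle\sqrt u\rangle_Q$ takes the same value at both. So \eqref{eq:gap} gives
$$
T_x'\le\frac8\ell\,\nu\big[(\nabla_x\sqrt u)^2;O_x\big]\le\frac C\ell\,\cE_Q(\sqrt u)\le\frac C\ell\sum_{z\in Q}I_n(z).
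$$
A block has at most $(\kappa+1)\ell$ sites. Therefore
\begin{equation} \label{eq:T1}
\sum_{x\in S_n}T_x'\le C\sum_{z:\ |d(o,z)-n|\le(\kappa+1)\ell}I_n(z).
\end{equation}

\smallskip
\noindent\emph{Step 4: the block contains no other particle.} Considering $s\le e^\ell$ and $s>e^\ell$ separately, we see that for $s>1$,
$$
\varphi(s)^2\le\ell^2s^{2/\ell}\le e^2\ell^2\big(1+e^{-\ell}s\big).
$$
Moreover $\nu[\tilde c_x\tilde us]\le\nu[u^x]\le C$. Thus
$$
T_x''\le C\ell\,\nu[\tilde c_x\tilde u;O_x^c]+C\ell e^{-\ell}.
$$
On $O_x^c$, either $\eta_Q=\delta_x$ or $\eta_Q=0$. In the second case we use $\tilde u\le2\tilde u^x+2(\nabla_x\sqrt{\tilde u})^2$ and flip the spin at $x$. This yields
$$
\nu[\tilde c_x\tilde u;O_x^c]\le CI_{n+1}(x)+C\nu[u;\eta_Q=\delta_x].
$$
Lemma \ref{lem:single}, applied to $\sqrt u$ on $Q$, now gives
\begin{equation} \label{eq:T2}
T_x''\le C\ell\sum_ze^{-c\,d(x,z)}I_{n+1}(z)+C\ell e^{-c\ell}.
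\end{equation}

\smallskip
\noindent\emph{Step 5: absorbing the boundary terms.} By \eqref{eq:Tx}, \eqref{eq:T1} and \eqref{eq:T2},
$$
\sum_{x\in S_n}T_x\le\sum_za_n(z)I_{n+1}(z)+C\ell Ne^{-c\ell},
$$
where
$$
a_n(z)=C\,\one\big\{|d(o,z)-n|\le(\kappa+1)\ell\big\}+C\ell\sum_{x\in S_n}e^{-c\,d(x,z)}.
$$
The spheres $S_n$ are disjoint and the growth is subexponential. So we can choose $\alpha_2$, depending only on $q$ and $F$, such that $\sum_na_n(z)\le\alpha_2\ell$ for all $z$. By \eqref{eq:weights} and the monotonicity of $I_n$,
$$
w_nI_{n+1}(z)\le\frac1{\alpha_2\ell}\sum_jw_jI_j(z).
$$
Hence the boundary terms with $n<m+R$ contribute at most $J(f)+C\ell Ne^{-c\ell}$. Choose $\alpha_1$ so that this error is at most $N^{-2}/2$.

For $n=m+R$ we simply use $\varphi(s)\le\ell s$, which bounds the sum of the boundary terms by $C\ell N$. By \eqref{eq:scale}, $w_{m+R}\le e^{-\beta R}\le N^{-5}$ for large $R$, so these terms contribute at most $N^{-2}/2$. Adding the bulk terms finishes the proof.
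\end{proof}

\subsection{Third Stage.} \label{thirdstage}

We keep the notation of the second stage, take $R$ large and write $D=D_o$.

\begin{lemma} \label{lem:conditioned}
Let $\eta\in\Omega$, $t>0$ and $\emptyset\ne\cA\subset\Omega$, and put $Z=\PP^\eta(\eta_t\in\cA)$. For $0\le s\le t$, let $g_s$ be the density of the law of $\eta_s$ under $\PP^\eta(\,\cdot\,|\,\eta_t\in\cA)$. There is a continuous nondecreasing function $K$ on $[0,t]$, with $K(0)=0$ and $K(t)=\log(1/Z)$, such that
$$
\Psi(s)=\Phi(g_s)+\ell K(s)+N^{-2}s
$$
is continuous on $[0,t]$ and satisfies $\Psi'(s)\ge J(g_s)\ge0$ on $(0,t)$.
\end{lemma}

\begin{proof}
Let $h_s=P_{t-s}\one_\cA$. By irreducibility, $h_s>0$ on $\Omega$ and $g_s$ is admissible for $0<s<t$. The conditioned process is Markov, and it flips $x$ at rate $c_xb_x\rho_x$, where $\rho_x=h_s^x/h_s$. Define
$$
K(s)=\nu[g_s\log h_s]-\log Z=Z^{-1}\EE^\eta\big[(h_s\log h_s)(\eta_s)\big]-\log Z .
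$$
This function is continuous and has the stated boundary values. Since $\partial_sh_s=-\cL h_s$,
$$
K'(s)=\sum_x\nu\big[g_s\,c_xb_x\,(\rho_x\log\rho_x-\rho_x+1)\big]\ge0 .
$$
Differentiating the marginal entropies gives
$$
-\frac{d}{ds}\Phi(g_s)=\sum_x\nu\big[g_s\,c_xb_x\,\rho_x\nabla_x\psi_{g_s}\big].
$$
Apply the inequality $\rho y\le(e^y-1)+(\rho\log\rho-\rho+1)$ with $y=\nabla_x\psi_{g_s}/\ell$. By Lemma \ref{lem:key}, the right side is at most $-J(g_s)+N^{-2}+\ell K'(s)$.
\end{proof}

\begin{lemma} \label{lem:window}
If $R$ is large and $D(\eta)\le2R$, then
\begin{itemize}
\item[(i)] $\PP^\eta(D(\eta_t)>4R)\le N^{-6}$ for every $t\le N^2$;
\item[(ii)] $\displaystyle\int_0^{N^2}\PP^\eta\big(R<D(\eta_t)\le4R\big)\,dt\le CN$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $m=3R$ and $\cA=\{D>4R\}\cap\Omega$, and suppose that $Z>N^{-6}$. By \eqref{eq:poisson} and \eqref{eq:scale}, for $s\le R/4$,
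$$
\PP^\eta\big(D(\eta_s)>3R\big)\le e^{2s-R}\le e^{-R/2}\le Z/2 .
$$
Consequently $t>R/4$, and $\nu[g_s;D\le3R]\ge1/2$ for $s\le R/4$. Average Lemma \ref{lem:production} over the balls $\Lambda_n$ with the weights $w_n$. Since $\Psi(s)\ge\Phi(g_s)$, Lemma \ref{lem:conditioned} gives
\begin{equation} \label{eq:ode}
\Psi'(s)\ge\frac{c_1}2-\frac{\Psi(s)}{C_1j}\qquad\text{for } 0<s\le R/4\ \text{ and }\ j_0\le j\le R .
\end{equation}
We have $\Psi(0)\ge-CN$. Using \eqref{eq:ode} with $j=j_0$ on $[0,R/8]$, we get
$$
\Psi(R/8)\ge-CNe^{-R/(8C_1j_0)}\ge-1 .
$$
Using it with $j=R$ on $[R/8,R/4]$, we then get $\Psi(R/4)\ge cR-1$. As $\Psi$ is nondecreasing, $\Psi(t)\ge cR-1$.

On the other hand, on $\cA$ all the balls $\Lambda_m,\dots,\Lambda_{m+R}$ are empty, so $\Phi(g_t)=0$. Therefore
$$
cR-1\le\Psi(t)\le\ell\log(1/Z)+1\le6\ell\log N+1 ,
$$
which contradicts \eqref{eq:scale} for large $R$.

\smallskip
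(ii) Take $m=4R$, $t=N^2$ and $\cA=\Omega$. Then $K=0$, and Lemma \ref{lem:conditioned} yields $\int_0^{N^2}J(g_s)\,ds\le CN$. Apply \eqref{eq:rare} on $\Lambda_n$ to the square root of the marginal of $g_s$, with $S=\{R<D\le4R\}$. Since $\nu(S)\le p^R$, averaging over $n$ gives
$$
\PP^\eta\big(R<D(\eta_s)\le4R\big)\le CJ(g_s)+Cp^R .
$$
Integrate in $s$ and note that $N^2p^R\le1$ for large $R$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:holes}.}

Put $T=N^2$, and let $\zeta$ be uniform on $[0,T]$ and independent of the process. Suppose that $D_o(\eta)\le2R$. By \eqref{eq:poisson}, the $L^2$ norm of $D_o(\eta_\zeta)$ is at most $2R+T+1$. Lemma \ref{lem:window} and the Cauchy-Schwarz inequality then give
\begin{equation} \label{eq:drift}
\EE^\eta[D_o(\eta_\zeta)]\le R+4R\,\frac CN+(2R+T+1)N^{-3}\le\frac{3R}2
\end{equation}
for large $R$. The final bound is trivial if all vertices lie within distance $R$ of $o$, so it holds for every $o\in V$. From now on $R$ and $T$ are fixed constants.

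Let $x\in V$ and suppose that $D_x(\eta)\ge2R$. On a geodesic from $x$ to a nearest particle, let $o$ be the vertex at distance $2R$ from that particle. Then
$$
D_x(\eta_\zeta)-D_x(\eta)\le Y:=D_o(\eta_\zeta)-2R .
$$
By \eqref{eq:drift}, $\EE^\eta[Y]\le-R/2$. Also $Y\ge-2R$, and $Y$ is stochastically dominated by a Poisson variable of mean $T$. A second order expansion therefore gives $\EE^\eta[e^{\theta Y}]\le1-\theta R/4$ for a small enough constant $\theta\le1$.

Let $W=e^{\theta D_x}$. By \eqref{eq:poisson}, $P_tW\le e^{2t}W$. Using this bound when $D_x(\eta)<2R$, we conclude that on all of $\Omega$,
$$
\frac1T\int_0^TP_tW\,dt\le(1-c)W+C .
$$
To pass to fixed times we use a standard device (compare \cite{dmt}). The function
$$
\widetilde W=\int_0^T\Big(1-\frac tT\Big)P_tW\,dt
$$
satisfies $\widetilde W\le CW$. It also satisfies $P_TW\le C\widetilde W$, because $P_TW\le e^{2T}P_tW$ for $t\le T$. Integration by parts gives
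$$
\cL\widetilde W=\frac1T\int_0^TP_tW\,dt-W\le-c\widetilde W+C .
$$
Hence $P_{T+t}W\le CP_t\widetilde W\le C(e^{-ct}W+1)$. Times smaller than $T$ are covered by $P_tW\le e^{2T}W$, and the proposition is proved. \qed

\section{Proof of Proposition \ref{prop:entropy}} \label{sec:entropy}

Here we use only Proposition \ref{prop:holes}, the inequality \eqref{eq:gap} and subexponential growth. The entropy is bounded by the Dirichlet form without constraints, whereas it is dissipated at the rate of the constrained form. The difference between the two comes from configurations with a large empty ball. We show that their contribution is a small fraction of the unconstrained form at earlier times.

Take $\tau=\max\{1,\theta/c_0\}$, and set $D_x(\bar0)=\infty$. By Proposition \ref{prop:holes}, for all $x$, $k$ and $t$,
\begin{align}
\nu[f_t;D_x>k]&\le2C_0e^{-\theta k}, \label{eq:h1}\\
P_{2\tau k}\one\{D_x>k\}&\le\one\{D_x>2k\}+2C_0e^{-\theta k}. \label{eq:h2}
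\end{align}
Moreover $\nu(D_x>k)\le p^k$ for $k\le|V|$. Put $g_t=\sqrt{f_t}$ and
$$
H(t)=\nu[f_t\log f_t],\qquad I(t)=\cE_V(g_t),\qquad U(t)=\sum_x\nu[\Var_xg_t].
$$
The usual entropy dissipation inequality and the logarithmic Sobolev inequality for the product measure $\nu$ (see \cite{dsc}) give
\begin{equation} \label{eq:lsi}
H'\le-I,\qquad H\le CU,\qquad H(0)\le C|V| .
\end{equation}

Fix an integer $M\ge2e^2\kappa\tau$ and define
$$
\sigma_{x,r}(t)=g_t-\nu_{B(x,r)}g_t,\qquad X_k(t)=\sum_x\nu\big[\sigma_{x,Mk}(t)^2;D_x>k\big].
$$
By the Efron-Stein inequality,
\begin{equation} \label{eq:es}
\sum_x\nu\big[\sigma_{x,r}(t)^2\big]\le F(r)\,U(t).
\end{equation}

\begin{lemma} \label{lem:back}
There are constants $c_2,k_1$ such that, for integers $k$ with $k_1\le k\le|V|$,
\begin{itemize}
\item[(i)] $U(t)\le CF(Mk)\,I(t)+X_k(t)/q$ for $t\ge0$;
\item[(ii)] $X_k(t)\le|V|e^{-c_2k}$ for $t\ge0$;
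\item[(iii)] $X_k(t)\le2X_{2k}(t-2\tau k)+e^{-c_2k}\,U(t-2\tau k)$ for $t\ge2\tau k$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x$ and write $B=B(x,Mk)$ and $\sigma=\sigma_{x,Mk}(t)$.

\smallskip
(i) Decomposing the variance according to whether $B$ is empty, we find
$$
\Var_Bg_t=\nu_B\big[(g_t-\langle g_t\rangle_B)^2;\eta_B\ne0\big]+\frac{\nu_B[\sigma^2;\eta_B=0]}{1-p^{|B|}} .
$$
With \eqref{eq:gap}, this gives
$$
\nu[\Var_xg_t]\le\nu[\Var_Bg_t]\le C\cE_B(g_t)+q^{-1}\nu[\sigma^2;D_x>k].
$$
Now sum over $x$.

\smallskip
(ii) We have $\sigma^2\le f_t+\nu_Bf_t$, and $\nu_Bf_t$ is independent of $\{D_x>k\}$ under $\nu$. By \eqref{eq:h1}, $\nu[\sigma^2;D_x>k]\le2C_0e^{-\theta k}+p^k$.

\smallskip
(iii) Let $s=2\tau k$, and abbreviate $\sigma_r=\sigma_{x,r}(t-s)$. Let $\xi_0$ have law $\nu$, and obtain $\xi_0'$ from it by resampling the spins in $B$. Run FA1f processes $\xi,\xi'$ from these configurations with the same Harris scheme. By reversibility, $f_t=P_sf_{t-s}$. Jensen's inequality and the convexity of $(\sqrt a-\sqrt b)^2$ give
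\begin{align*}
\nu[\sigma^2;D_x>k]&\le\EE\big[(g_t(\xi_0)-g_t(\xi'_0))^2;D_x(\xi_0)>k\big]\\
&\le\EE\big[(g_{t-s}(\xi_s)-g_{t-s}(\xi'_s))^2;D_x(\xi_0)>k\big].
\end{align*}

Let $r_*$ be the smallest integer $r\ge2Mk$ such that no chain in $[0,s]$ starting in $B$ leaves $B(x,r)$. The configurations $\xi_s$ and $\xi_s'$ agree outside $B(x,r_*)$, so
$$
\big(g_{t-s}(\xi_s)-g_{t-s}(\xi'_s)\big)^2\le2\sigma_{r_*}(\xi_s)^2+2\sigma_{r_*}(\xi_s')^2 .
$$
The variable $r_*$ depends only on the ring times. Conditionally on these times, each of $\xi_s$ and $\xi_s'$ has law $\nu$, because every single update preserves $\nu$. For $r>2Mk$, the event $\{r_*=r\}$ requires a chain with $r-Mk$ steps, so \eqref{eq:speed} gives $\PP(r_*=r)\le F(r)e^{-r/2}$. Hence
\begin{align*}
\nu[\sigma^2;D_x>k]\le{}&2\EE\big[\sigma_{2Mk}(\xi_s)^2;D_x(\xi_0)>k\big]\\
&+2\EE\big[\sigma_{2Mk}(\xi'_s)^2;D_x(\xi_0)>k\big]\\
&+4\sum_{r>2Mk}F(r)e^{-r/2}\,\nu[\sigma_r^2].
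\end{align*}

By reversibility and \eqref{eq:h2}, the first expectation equals
$$
\nu\big[\sigma_{2Mk}^2\,P_s\one\{D_x>k\}\big]\le\nu[\sigma_{2Mk}^2;D_x>2k]+2C_0e^{-\theta k}\nu[\sigma_{2Mk}^2].
$$
The process $\xi'$ is independent of the restriction of $\xi_0$ to $B$, so the second expectation is at most $p^k\nu[\sigma_{2Mk}^2]$. Summing over $x$ and using \eqref{eq:es}, we see that $X_k(t)-2X_{2k}(t-s)$ is at most
$$
C\Big(F(2Mk)\big(e^{-\theta k}+p^k\big)+\sum_{r>2Mk}F(r)^2e^{-r/2}\Big)\,U(t-s).
$$
Since $F$ is subexponential, this proves (iii) for suitable $c_2$ and $k_1$.
\end{proof}

We can now prove Proposition \ref{prop:entropy}. As $H$ is nonincreasing, it is enough to bound $H(T)$ for $T\le|V|$. Let $0<\epsilon\le\min\{1,c_2/(16\tau)\}$, and for a function $Y$ of time write
$$
\widehat Y=\int_0^Te^{\epsilon t}\,Y(t)\,dt .
$$
The constants below do not depend on $\epsilon$ or $T$.

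Let $k_1\le k\le|V|$ be so large that $e^{c_2k/8}\ge2$. Use part (ii) of the lemma for $t<2\tau k$ and part (iii) for the remaining times. Since $e^{2\tau k\epsilon}\le e^{c_2k/8}$, we obtain
$$
e^{c_2k/4}\widehat X_k\le\one\{2\tau k\le T\}\,e^{c_2(2k)/4}\widehat X_{2k}+e^{-c_2k/2}\big(\widehat U+2\tau k|V|\big).
$$
When the indicator equals one we have $2k\le|V|$, so the inequality can be applied again with $2k$ in place of $k$. Iterate it along $k=k_0,2k_0,4k_0,\dots$ until the indicator vanishes. If the constant $k_0$ is large enough, the result is
$$
\widehat X_{k_0}\le\frac q2\,\widehat U+C|V| .
$$
Here we assumed $|V|\ge k_0$; for smaller graphs the proposition follows from $H\le C|V|$.

Part (i) of the lemma now gives $\widehat U\le C(\widehat I+|V|)$. Combining this with \eqref{eq:lsi},
$$
e^{\epsilon T}H(T)+\widehat I\le H(0)+\epsilon\widehat H\le C|V|+C\epsilon\,\widehat I .
$$
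Choosing $\epsilon$ with $C\epsilon\le1$, we conclude that $H(T)\le C|V|e^{-\epsilon T}$. \qed

\section{Proof of Theorem \ref{theorem:tree}} \label{sec:tree}

For small $q$, an isolated particle moves at a rate of order $q$ and branches at a rate of order $q^2$. On a nonamenable graph the branching is too slow to make up for the escape to infinity. We make this precise with a Lyapunov function.

Let $\kappa$ be the maximal degree and $\Delta h(x)=\sum_{z\sim x}(h(z)-h(x))$. By Cheeger's inequality \cite{dodziuk}, the spectrum of $-\Delta$ on $\ell^2(V)$ lies in $[2\lambda,\infty)$ for some $\lambda>0$. So $h=\int_0^\infty e^{\lambda t}e^{t\Delta}\one_{\{y\}}\,dt$ is finite and positive, and $\Delta h\le-\lambda h$. In particular $\sum_{z\sim x}h(z)\le\kappa h(x)$.

Let $n_x$ be the number of occupied neighbors of $x$, and put $\epsilon=\lambda/(4\kappa)$. For a finite configuration define
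$$
W(\eta)=\sum_x\eta(x)\,h(x)\Big(\frac1{1+n_x}+\epsilon\Big).
$$

We first consider the disappearance of particles. If $x$ is occupied and $n_x=0$, these transitions do not affect its term. If $n_x\ge1$, then $x$ and each of its occupied neighbors disappear at rate $p$. The resulting drift of $\eta(x)/(1+n_x)$ is
$$
-\frac p{1+n_x}+p\,n_x\Big(\frac1{n_x}-\frac1{1+n_x}\Big)=0 .
$$
So these transitions contribute $-\epsilon p\,h(x)$ to $\cL W$ for each occupied $x$ with $n_x\ge1$.

A particle is born at rate $q$ at each empty site $z$ with $n_z\ge1$. This changes $W$ by at most
$$
\sum_{x\sim z}\eta(x)\Big[\Big(\frac12+\epsilon\Big)h(z)-\frac12\,h(x)\one\{n_x=0\}\Big].
$$
Collect the contributions according to the occupied site $x$. If $n_x=0$, all neighbors of $x$ are empty, and its total contribution to $\cL W$ is at most
$$
q\Big(\frac12\Delta h(x)+\epsilon\kappa h(x)\Big)\le-\frac{q\lambda}4\,h(x).
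$$
If $n_x\ge1$, the total is at most $\big(q(\frac12+\epsilon)\kappa-\epsilon p\big)h(x)$. This is also at most $-q\lambda h(x)/4$ when $q$ is smaller than some $q_0(G)>0$. Hence $\cL W\le-cqW$ with $c=\lambda/(4+4\epsilon)$.

The number of particles is dominated by a Yule process, so the chain on finite configurations does not explode. Stopping it when it leaves a large finite set of configurations and applying Fatou's lemma, we get
$$
\epsilon\,h(x)\,\PP^{\delta_y}\big(\eta_t(x)=1\big)\le\EE^{\delta_y}[W(\eta_t)]\le(1+\epsilon)\,h(y)\,e^{-cqt},
$$
which proves the theorem. \qed

\end{document}
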